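\documentclass[a4paper,reqno,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{\bf Harmonic Functions without Critical Points\\ on Open Riemannian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every connected noncompact smooth Riemannian manifold of dimension at least three carries a harmonic function without critical points. Nothing is assumed about curvature, completeness, topology or analyticity. More precisely, a harmonic function whose gradient does not vanish on a Runge compact set is a limit there of global harmonic functions whose gradients vanish nowhere. In particular, every smooth anisotropic conductivity admits a single boundary voltage whose potential has no critical point. The proof first steers certain tangency points away along prescribed arcs, by local harmonic realization and Runge approximation. It then fills the remaining region with a large oscillating harmonic field.
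\end{abstract}

\tableofcontents

\section{Introduction}

A harmonic function without critical points is the potential of a steady irrotational flow with no stagnation point. On a noncompact manifold, topology does not forbid such a function, since a smooth function without critical points always exists~\cite{Hirsch}. Whether it can be chosen harmonic for a given metric is a question of analysis. For oriented surfaces the answer is positive by the theorem of Gunning and Narasimhan~\cite{GN}. The corresponding problem for holomorphic functions on Stein manifolds, recorded in Gromov's book~\cite{Gromov}, was solved by Forstneri\v c~\cite{Forstneric}.

\medskip

This paper settles the Riemannian problem in every dimension $n\ge3$. As far as we know, it was open in each of these dimensions, even for a general smooth metric on a closed ball. The two complex-analytic proofs use operations that are unavailable here: the first writes the derivative as an exponential, and the second composes with holomorphic maps.

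\medskip

Several lines of earlier work come close. The Runge theorem of Lax and Malgrange~\cite{Lax,Malgrange}, combined with general position, gives the harmonic embeddings of Greene and Wu~\cite{GW}. In hybrid imaging, the same combination gives finitely many solutions satisfying nonvanishing constraints jointly~\cite{AC}. For a single function, general position only makes the critical points isolated, and nondegenerate ones survive every small perturbation. For isotropic conductivities, the complex geometrical optics solutions of Sylvester and Uhlmann~\cite{SU} have nonvanishing gradients on bounded domains; see~\cite{BU}. These solutions rest on limiting Carleman weights, which exist only for special metrics~\cite{DKSU}. In the negative direction, Alberti, Bal and Di Cristo~\cite{ABD} showed that in dimension three no boundary datum avoids critical points for all conductivities at once. Finally, Enciso and Peralta-Salas~\cite{EPS} prescribed regular level sets of global harmonic functions by local solution and Runge approximation. Their method gives no information far from those level sets.

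\medskip

Our starting point is the work of Ammari, Hmidi and Yang~\cite[Sections 3--4]{AHY} on point vortices. They move finitely many points along disjoint arcs with one harmonic potential. The potential is realized near the arcs, made global by a Runge theorem proved by duality, and taken so large that it dominates the given field. We apply this scheme to other objects, namely the points where a hypersurface is tangent to the level sets of a harmonic function, and certain curves joining them. The additional difficulty is that a Runge approximant is uncontrolled away from the arcs, whereas our conclusion concerns every point. To handle the remaining region, we construct the dominating field explicitly. Its building blocks are complex-phase approximate solutions of the type introduced by H\"ormander~\cite[Chapter VI]{H63}. The zeros of their sum are wave dislocations in the sense of Nye and Berry~\cite{NB}.

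\subsection{Formulation of the problem}

Throughout the paper,
\begin{equation}\tag{H}\label{H}
M \text{ is a connected noncompact $C^\infty$ Riemannian manifold without boundary, of dimension } n\ge3 .
\end{equation}
A real function $u$ is \emph{harmonic} if $\Delta u=0$ for the Laplace--Beltrami operator. It is \emph{noncritical} on a set if $du\ne0$ at each point of that set. A compact set $K\subset M$ is \emph{Runge} if no component of $M\setminus K$ is relatively compact. The norm $C^k(K)$ involves all ambient derivatives of order at most $k$ at the points of $K$. A function is \emph{flat} on $K$ if it vanishes there with all its derivatives. The dot product is extended bilinearly to complex vectors.

\subsection{Main results}

\begin{theorem}[Noncritical Runge approximation]\label{thm:main}
Assume \eqref{H}. Let $K\subset M$ be a Runge compact set, and let $u$ be harmonic near $K$ and noncritical on $K$. For every $\varepsilon>0$ there is a harmonic function $v$ on $M$ such that
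\[
\|v-u\|_{C^1(K)}<\varepsilon,\qquad dv\ne0\ \text{ everywhere on } M.
\]
\end{theorem}

Taking $K$ empty gives the existence statement.

\begin{corollary}\label{cor:exist}
Every manifold satisfying \eqref{H} carries a harmonic function without critical points.
\end{corollary}

\begin{corollary}\label{cor:cond}
Let $\Omega\subset\R^n$, $n\ge3$, be a bounded smooth domain, and let $\mathsf a$ be a smooth symmetric positive definite matrix field on $\overline\Omega$. There is $f\in C^\infty(\partial\Omega)$ such that the solution of $\operatorname{div}(\mathsf a\nabla u)=0$, $u|_{\partial\Omega}=f$, has no critical point in $\overline\Omega$.
\end{corollary}

The idea of the proof is as follows. It suffices to extend a noncritical harmonic function $u$, approximately, across a collar attached to a compact domain with boundary $S$. We add a harmonic wave which is negligible on one side of $S$ and huge on the other. Away from its dislocations, the gradient of the wave turns in a two-dimensional plane. The sum has no critical point near $S$ if $\nabla u$ avoids this plane. This requires a function $\theta$ on $S$ with $d(u|_S)\wedge d\theta\ne0$, which never exists on a closed hypersurface. We therefore first steer the set where this condition fails out of the collar.

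\medskip

There is a second difficulty. The frequency of our wave increases across the collar, and this creates dislocations. We arrange that the wave is strictly monotone, in the same direction as $u$, along each of them.

\medskip

Section~\ref{sec:runge} proves the approximation tools and reduces the problem to a collar. Section~\ref{sec:steer} carries out the steering, Section~\ref{sec:wave} constructs the wave, and Section~\ref{sec:proof} concludes. Appendix~\ref{app} states the classical results that we use.

\medskip
\noindent\textbf{Declaration of AI use.} This manuscript was written by an AI system and has not been refereed.

\section{Harmonic approximation and Runge theory}\label{sec:runge}

Since the metric is only smooth, the Cauchy--Kovalevskaya theorem is not available. We use formal solutions in its place, together with a Runge theorem that applies to them.

\subsection{Local realization and global approximation}

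\begin{lemma}[Local realization]\label{lem:local}
Let $F_0$ be smooth near a closed coordinate box, and let $z_1$ and $\tau$ be two of the coordinates. Assume that $F_0$ is harmonic on $\{\tau<\tau_0\}$. There is a smooth function $F$ on the box such that $F=F_0$ on $\{z_1=0\}\cup\{\tau<\tau_0\}$ and $\Delta F$ is flat on $\{z_1=0\}$.
\end{lemma}

\begin{proof}
Look for a formal series $F_0+\sum_{j\ge2}a_jz_1^j$, with $a_j$ independent of $z_1$. The coefficient of $\partial_{z_1}^2$ in $\Delta$ is positive, so the equation determines the $a_j$ recursively. They vanish for $\tau<\tau_0$. Borel summation with cutoffs in $z_1$ gives $F$.
\end{proof}

\begin{theorem}[Runge approximation]\label{thm:runge}
Let $K$ be a Runge compact set in a Riemannian manifold $M$ with no compact component. Let $F\in C^\infty(M)$ be such that $\Delta F$ is flat on $K$. For every $k$, the function $F$ is a limit in $C^k(K)$ of functions harmonic on $M$.
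\end{theorem}

\begin{proof}
This is the classical duality argument. A linear functional that is continuous for the $C^k(K)$ seminorm is a distribution $T$ supported in $K$. Suppose that $T$ annihilates all global harmonic functions. By Proposition~\ref{prop:malgrange} and the open mapping theorem, $T=\Delta\phi$ for a compactly supported distribution $\phi$.

Outside $K$ the distribution $\phi$ is harmonic. Each component of $M\setminus K$ contains an open set where $\phi=0$, so unique continuation gives $\operatorname{supp}\phi\subset K$. A distribution supported in $K$ annihilates the functions flat on $K$; see~\cite[Theorem 2.3.3]{H1}. Hence $T(F)=\phi(\Delta F)=0$, and the Hahn--Banach theorem concludes.
\end{proof}

\subsection{Reduction to a collar}

Let $D$ be a compact $n$-manifold, each component of which has nonempty boundary, and put $S=\partial D$. Attach an open collar,
\[
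\widehat D=D\cup\big(S\times[0,\infty)\big),
\]
and give $\widehat D$ any smooth metric. Extend the collar coordinates $(x,t)$ into $D$, to $S\times[-1,\infty)$, and set $t=-1$ on the rest of $D$. The compact set $K_0=\{t=-1\}$ is called the \emph{core}. For a smooth function $\varphi:S\to(-1,\infty)$ and $a>0$, put
\[
D_\varphi^a=K_0\cup\{(x,t):t\le\min(\varphi(x),a)\}.
\]
Suppose that a compact set contains $K_0$, and contains with each $(x,t)$ the vertical segment below it. Then it is Runge in $\widehat D$, because each point outside it lies on a vertical ray that avoids it.

\begin{proposition}[Extension across a collar]\label{prop:collar}
Let $n\ge3$, and let $u$ be harmonic near $D$ and noncritical on $D$. Then $u$ is a limit in $C^1(K_0)$ of functions that are harmonic and noncritical near $\{t\le1\}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Proposition~\ref{prop:collar}]
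Let $L\supset K$ be another Runge compact set. We first approximate $u$ in $C^1(K)$ by global harmonic functions noncritical on $L$.

Choose a compact smooth domain $L^+$ containing $L$ in its interior. By Theorem~\ref{thm:runge}, we may assume that $u$ is harmonic on $M$. The same theorem, applied to points and local harmonic coordinates, gives finitely many global harmonic functions whose differentials span the cotangent spaces near $L^+$. Adding a small generic combination of them, we may assume that the critical points of $u$ near $L^+$ are nondegenerate. They are then finite in number and lie outside $K$. After moving $\partial L^+$ slightly, none lies on $\partial L^+$.

Since $K$ is Runge, each critical point in $L^+$ can be joined, inside $\operatorname{int}L^+\setminus K$, to a point $o_i\notin L$. As $n\ge3$, the arcs can be taken embedded and disjoint. Thicken them to disjoint smooth closed balls $H_i\subset\operatorname{int}L^+\setminus K$, and set
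\[
D=L^+\setminus\bigcup_i\operatorname{int}H_i.
\]
Then $u$ is noncritical on $D$. The sets $H_i\setminus\{o_i\}$ and a thin exterior collar of $\partial L^+$ form an open collar of $\partial D$. We can parametrize it so that $K\subset K_0$ and $L\subset\{t\le1\}$. Proposition~\ref{prop:collar}, followed by Theorem~\ref{thm:runge} on $L$, gives the required approximation.

Now exhaust $M$ by Runge compact sets $K\subset L_1\subset L_2\subset\cdots$. We obtain global harmonic functions $u_j$, noncritical on $L_j$, with $\|u_1-u\|_{C^1(K)}<\varepsilon/2$ and
\[
\|u_{j+1}-u_j\|_{C^1(L_j)}<2^{-j-1}\min\Big(\varepsilon,\ \min_{i\le j}\min_{L_i}|du_i|\Big).
\]
Their limit $v$ is harmonic, and $|dv|\ge\frac12\min_{L_i}|du_i|$ on $L_i$. Moreover, $\|v-u\|_{C^1(K)}<\varepsilon$.
\end{proof}

\section{Steering of the tangencies}\label{sec:steer}

In this section we deform $S$ into a graph whose relevant part carries a phase function transverse to the harmonic function.

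\begin{theorem}\label{thm:steer}
Under the assumptions of Proposition~\ref{prop:collar}, and after a change of the collar coordinates supported near finitely many points of $S$, the following holds. For every $\varepsilon>0$ there are a harmonic function $v$ on $\widehat D$, a smooth function $\varphi:S\to(-1,\infty)$, and a smooth function $\theta$ defined near $\{\varphi\le2\}\subset S$, such that
\begin{itemize}
\item $\|v-u\|_{C^1(K_0)}<\varepsilon$, and $v$ is noncritical on $D_\varphi^2$;
\item the function $f(x)=v(x,\varphi(x))$ satisfies $df\wedge d\theta\ne0$ on $\{\varphi\le2\}$.
\end{itemize}
\end{theorem}

\noindent\textbf{Strategy of the proof.} For a generic $\theta$, the form $d(u|_S)\wedge d\theta$ vanishes on a compact curve $\Gamma$, and $u|_\Gamma$ has a finite set $\cP$ of critical points. We steer the points of $\cP$ up their vertical lines, using thin tubes whose walls are level sets. The rest of $\Gamma$ then consists of arcs on which the function is monotone. We steer these arcs upward along thin vertical strips.

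\medskip

We first put the data in general position. A small smooth perturbation of $u|_S$ extends, by the Dirichlet problem, to a small harmonic perturbation of $u$ in $D$. Any smooth extension of the latter has a Laplacian flat on $D$. By Theorem~\ref{thm:runge} and Proposition~\ref{prop:generic}, we may therefore assume that $u$ is harmonic on $\widehat D$, noncritical on $D$, and that $(u|_S,\theta)$ is a generic pair for some $\theta\in C^\infty(S)$. Let $\Gamma$ and $\cP$ be as above. Since $du\ne0$ on $S$, we can tilt the vertical lines near $\cP$ so that $\partial_tu\ne0$ on $\cP$.

\subsection{Steering points along arcs}

The construction is made at all points $p\in\cP$ simultaneously. We write it for $\partial_tu(p)>0$; in the other case, change the sign of $u$ in the local formulas.

Put $c=u(p)$. Take coordinates $x$ on $S$ centred at $p$, and denote coordinate balls by $B_\varrho$. Over a small ball, choose a vertical coordinate $s$, increasing in $t$, such that
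\[
u=c+s\quad\text{for }|s|\le s_0,\qquad s=t\quad\text{for }t\ge1.
\]
There $S$ is a graph $s=\gamma(x)$ with $\gamma(0)=0$. Fix $\varrho<s_0$ so small that $|\gamma|<s_0/4$ on $B_{4\varrho}$.

Choose a compact smooth domain $\widetilde D$, bounded by a graph over $S$, on which $u$ is noncritical. We require that $\partial\widetilde D$ lie strictly above $S$ outside the balls $B_{2\varrho}$. Over $B_{4\varrho}$ we require it to have an equation $s=\widetilde\gamma(x)$, where
\[
0\le\widetilde\gamma\le s_0/2,\qquad \widetilde\gamma=0\ \text{ on }B_\varrho,\qquad \widetilde\gamma=s_0/2\ \text{ outside }B_{2\varrho}.
\]

Let $\kappa$ be smooth and nonincreasing on $(1,\infty)$, with $\kappa(R)=-\log(R-1)$ near $1$ and $\kappa=0$ on $[2,\infty)$. Set $\kappa=+\infty$ on $[0,1]$. For small $r$, define the tube
\[
T_r=\big\{|x|\le2r,\ \ 0\le s\le\min\big(4,\,r\kappa(|x|/r)\big)\big\}.
\]
Let $D_r$ be the union of $\widetilde D$ and the tubes. Let $v_r$ be harmonic in $D_r$, equal to $u$ on $\partial D_r\cap\partial\widetilde D$, and equal to the corresponding constant $c$ on the wall and top of each tube.

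\begin{lemma}\label{lem:tube}
As $r\to0$, we have $v_r\to u$ in $C^\infty$ on compact subsets of $\widetilde D\setminus\cP$, boundary points included. For small $r$, the function $v_r$ is noncritical on $D_r\cap\{t\le3\}$, and $\partial_sv_r>0$ on $\{s=r\kappa(|x|/r)<4,\ r<|x|\le\varrho\}$.
\end{lemma}

\begin{proof}
The functions $v_r-u$ are harmonic and uniformly bounded in $\widetilde D$. They vanish on $\partial\widetilde D$ outside the discs $E_r=\{s=0,\ |x|\le2r\}$. A bounded harmonic function vanishing on $\partial\widetilde D\setminus\cP$ is zero, so Schauder estimates give the first assertion.

\step{Bounds near the mouth of the tube.} Put $w=c-v_r$ and $Q=\{|x|\le\varrho,\ -\varrho\le s\le0\}$. For small $r$, we have $|s|/2\le w\le2|s|$ on the bottom and lateral faces of $Q$. On the rest of $\partial(Q\cup T_r)$, we have $w=0$. Hence $w>0$ inside, and Hopf's lemma gives the last assertion.

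Let $m_r=\max_{T_r}w$, which is attained on $E_r$. Since $|s|=c-u$ is harmonic in $Q$,
\begin{equation}\label{eq:barrier}
|s|/2\le w\le2|s|+m_r\quad\text{in }Q.
\end{equation}
The extension of $w$ by zero is subharmonic near $p$. It vanishes on a fixed proportion of every ball of radius $10r$ centred on $E_r$. The weak Harnack inequality gives $m_r\le(1-\epsilon_0)(20r+m_r)$, with $\epsilon_0>0$ independent of $r$. Thus $m_r=O(r)$.

\step{Exclusion of critical points.} Suppose that $z_r\in D_r\cap\{t\le3\}$ are critical points of $v_r$, along a sequence $r\to0$. They cannot accumulate in $\widetilde D\setminus\cP$. After extraction, one of the following three cases occurs at some $p$. In each of them, the rescaled metrics converge to a constant metric. The rescaled functions converge in $C^1$, up to the boundary, near the rescaled points $z_r$.

(a) We have $z_r\in Q$, $|z_r|\to0$ and $|z_r|/r\to\infty$. Divide the coordinates and $w$ by $|z_r|$. By \eqref{eq:barrier}, the limit $W$ is harmonic in $\{s<0\}$ and satisfies $|s|/2\le W\le2|s|$. By reflection and Liouville's theorem, it is a positive multiple of $|s|$. It has no critical point.

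(b) We have $|z_r|=O(r)$. Divide the coordinates and $w$ by $r$. The limit $W$ is positive and harmonic in $G=\{s<\kappa(|x|)\}$, and vanishes on $\partial G$. It satisfies $W\le2\max(-s,0)+C$, so $\nabla W$ is bounded. By Hopf's lemma, $\partial_sW<0$ on $\partial G$. The function $(\partial_sW)_+$, extended by zero, is bounded and subharmonic on $\R^n$, and vanishes on an open cone. The mean value inequality on large balls shows that it is zero. By the strong maximum principle, $\partial_sW<0$ on $\overline G$.

(c) We have $z_r\in T_r$ and $s(z_r)/r\to\infty$. Rescale by $r$ about the point of the axis at height $s(z_r)$, and divide $w$ by its value at that point. The interior and boundary Harnack inequalities~\cite{CFMS} give local bounds. The limit $W$ is positive and harmonic in the cylinder $\{|x|<1\}$, and vanishes on its wall. The maximum of $w$ on a cross-section of $T_r$ is nonincreasing in $s$, so $W$ is bounded for $s\ge0$. After a linear change of variables, Proposition~\ref{prop:cyl} shows that $dW\ne0$ on the closed cylinder.

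Each case contradicts $dv_r(z_r)=0$.
\end{proof}

\step{The new graph.} Fix a small $r$, write $v=v_r$, and then choose a small $\eta>0$. Let $\chi$ be a cutoff equal to $1$ on $B_{3\varrho}$ and supported in $B_{4\varrho}$. Define
\[
u^\flat=(1-\chi)\,v|_S+\chi\,(u|_S-\eta),
\]
and $u^\flat=v|_S$ outside these balls. This function is as close to $u|_S$ in $C^\infty$ as we wish, and differs from it by a constant on each $B_{3\varrho}$. Therefore $(u^\flat,\theta)$ is still generic, and the critical points of $u^\flat$ on its singular curve are exactly the points of $\cP$.

Let $\psi$ be a diffeomorphism of $S$, supported in the balls $B_{3\varrho}$, which fixes $\cP$ and maps $B_{2\varrho}$ into $\{|\gamma|<\eta/2\}$. Put $f=u^\flat\circ\psi$. Then $c-2\eta<f<c$ on $B_{2\varrho}$. We define $\varphi$ by the equation
\begin{equation}\label{eq:graph}
v(x,\varphi(x))=f(x),
\end{equation}
as follows.
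\begin{itemize}
\item Outside the balls $B_{4\varrho}$, take $\varphi=0$.
\item For $\varrho/2\le|x|\le4\varrho$, the function $v$ is close to $c+s$ in $C^1$ on $-s_0\le s\le\widetilde\gamma(x)$. Hence \eqref{eq:graph} has a unique solution strictly below $\partial\widetilde D$.
\item Over the part of $B_\varrho$ where the wall has height at most $7/2$, Lemma~\ref{lem:tube} gives a unique solution just below the wall, provided $\eta$ is small.
\item Over the remaining disc around $p$, extend $\varphi$ smoothly with $\varphi>3$.
\end{itemize}
These definitions agree on their overlaps, and $D_\varphi^3$ lies in the interior of $D_r$.

Replace $\theta$ by $\theta\circ\psi$, and let $\Gamma$ now denote the singular curve of $(f,\theta)$. We have obtained a function $v$, close to $u$ on $K_0$, which is harmonic and noncritical near $D_\varphi^3$. Equation~\eqref{eq:graph} holds on $\{\varphi\le3\}$, and all critical points of $f|_\Gamma$ lie in $\{\varphi>3\}$.

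\subsection{Steering curves and proof of the theorem}

Each component of $\Gamma$ contains a critical point of $f|_\Gamma$. Hence, for a regular value $b\in(2,3)$ of $\varphi|_\Gamma$, the set $\Gamma\cap\{\varphi\le b\}$ is a finite union of disjoint compact arcs. The function $f$ has nonzero derivative along these arcs, and $\varphi=b$ at their ends.

Around each arc choose coordinates $(s,z)\in I'\times B$, where now $s=f$ and $B\subset\R^{n-2}$ is a small ball. We require that $\Gamma=\{z=0\}$ in this chart, and that the arc be $I\times\{0\}$ with $I\Subset I'$. We take the charts disjoint and contained in $\{\varphi<3\}$. We also take them so thin that their intersection with $\{\varphi\le2\}$ lies in $I''\times B$, where $I''\Subset\operatorname{int}I$. Use $\tau=t-\varphi(x)$ as vertical coordinate, and consider the strip
\[
\Sigma=\{s\in I,\ z=0,\ 0\le\tau\le3\}.
\]

Let $\beta(\tau)$ be smooth, equal to $\tau$ for $\tau\le\tau_0$, and uniformly small for $\tau\ge0$, where $\tau_0>0$ is small. Apply Lemma~\ref{lem:local} to $F_0(s,z,\tau)=v(s,z,\beta(\tau))$. Doing so for each arc, we obtain a smooth function $F$ which equals $v$ near $D_\varphi^3$ and whose Laplacian is flat on the strips. Since $v(s,z,0)=s$, we have $\partial_sF>0$ on the strips, and $|F-s|$ is small there.

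The union of $D_\varphi^3$ and the strips is Runge. Theorem~\ref{thm:runge} gives a harmonic function $v'$ on $\widehat D$, as close to $F$ as we wish in $C^1$ on this union. In particular $v'$ is noncritical near the union, and $\partial_sv'>0$ near the strips.

Fix, before choosing $v'$, a cutoff $\chi_0\in C_c^\infty(B)$ equal to $1$ on $\frac12B$. After choosing $v'$, take a cutoff $H(z)$ with $H(0)=1$ and with very small support in $\frac12B$. Let $\chi_1\in C_c^\infty(\operatorname{int}I)$ be a cutoff equal to $1$ near $I''$. All these cutoffs take values in $[0,1]$. Set
\[
\varphi'=\varphi+3\chi_1(s)H(z),\qquad f'(x)=v'(x,\varphi'(x)).
\]
If the support of $H$ is small enough, then $v'$ is noncritical on $D_{\varphi'}^2$. Moreover, on $I''\times B$ we have $\partial_sf'>0$, and $|f'-s|$ is small. Near $\{\varphi\le2\}$ define
\[
\theta'(s,z)=\theta\big(s+\chi_0(z)(f'(s,z)-s),\,z\big)
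\]
in the charts, and $\theta'=\theta$ elsewhere.

For $z\in\frac12B$, the pair $(f',\theta')$ is the composition of $(f,\theta)$ with the local diffeomorphism $(s,z)\mapsto(f'(s,z),z)$. It is therefore singular only where $z=0$, and there $\varphi'>2$. On the rest of $\{\varphi\le2\}$, the pair $(f,\theta)$ is a submersion and $\varphi'=\varphi$. There $(f',\theta')$ is $C^1$-close to $(f,\theta)$, so it is a submersion as well. Since $\{\varphi'\le2\}\subset\{\varphi\le2\}$, the triple $(v',\varphi',\theta')$ proves Theorem~\ref{thm:steer}.\qed

\section{Oscillating harmonic fields}\label{sec:wave}

We now construct the field that fills the collar. In this section $U\times I$ is a Riemannian manifold, $I$ is an open interval containing $0$, and $\tau$ is the projection onto $I$. We assume that $\nabla\tau$ is tangent to the fibres $\{x\}\times I$. Functions on $U$ are extended constantly along the fibres.

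\begin{theorem}\label{thm:wave}
Let $\theta,y\in C^\infty(U)$ satisfy $d\theta\wedge dy\ne0$, and let $A\subset U\times I$ be compact. Let $u$ be a smooth function such that $u=y$ on $\{\tau=0\}$ and $du\ne0$ on $A\cap\{\tau\le0\}$. There are a neighbourhood $\Omega$ of $A$, a constant $c_0>0$, and harmonic functions $w_\lambda$ on $\Omega$, defined for large $\lambda$, such that
\[
|\nabla(u+w_\lambda)|\ge c_0\ \text{ on }A,\qquad
w_\lambda\to0\ \text{ in }C^\infty_{\rm loc}(\Omega\cap\{\tau<0\})\ \text{ as }\lambda\to\infty .
\]
\end{theorem}

\noindent\textbf{Strategy of the proof.} We superpose waves of size $e^{\lambda\rho(\tau)}$, each concentrated near a level set of $\theta$. Their sum can vanish only about midway between two consecutive level sets. A small alternating tilt of the phases makes $\rho$ strictly monotone along these dislocations. A correction of the phases and a small auxiliary wave then fix the sign of the derivative along them. A Carleman estimate turns the approximate solution into an exact one.

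\subsection{Construction of the approximate field}

\noindent\textbf{The weight.} Take $\Omega=U'\times I'\supset A$, with $U'\Subset U$ open and $I'\Subset I$ an open interval containing $0$. All bounds below are uniform on $\overline\Omega$. Let $\Pi$ be the plane field spanned by the orthogonal vectors $\nabla\tau$ and $\nabla\theta$. The superscript $\perp$ denotes the component orthogonal to $\Pi$. The field $Y=(\nabla y)^\perp$ does not vanish. Define $\rho=\rho(\tau)$ by
\[
\rho(0)=0,\qquad \rho'(\tau)=e^{\Lambda\tau}\big(2+\tanh(\tau/\epsilon)\big),
\]
and put
\[
h=\frac{|\nabla\rho|}{|\nabla\theta|}=\rho'\,\frac{|\nabla\tau|}{|\nabla\theta|},\qquad
\zeta=\nabla\rho+ih\nabla\theta,\qquad
m=\frac{\nabla\rho\cdot\nabla h}{2|\nabla\rho|^2}.
\]
Then $\zeta\cdot\zeta=0$, and $|\RE(Z\zeta)|=|Z||\nabla\rho|$ for $Z\in\mathbb C$.

We choose three constants in order. First, since $\rho''\ge\Lambda\rho'$, we can fix $\Lambda$ so large that, for every $\epsilon$, we have $m>0$ and $\rho$ satisfies the hypothesis of Proposition~\ref{prop:carleman}. Next, $(\nabla h)^\perp=\rho'\,(\nabla(|\nabla\tau|/|\nabla\theta|))^\perp$ is bounded independently of $\epsilon$. Fix $k$ with $k|Y|>|(\nabla h)^\perp|$. For $\sigma=\pm1$, the vector $n_\sigma=kY+\frac\sigma2(\nabla h)^\perp$ then satisfies
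\begin{equation}\label{eq:n}
n_\sigma\cdot Y>0,\qquad |n_\sigma|\le2k|Y|.
\end{equation}
Finally, $\rho'(0)=2$ and $\rho''(0)\ge1/\epsilon$. We can thus fix $\epsilon$ so small that
\begin{equation}\label{eq:spike}
m|\nabla\rho|>2k|\nabla u|\qquad\text{on }\overline\Omega\cap\{\tau=0\}.
\end{equation}

\step{Formal phases.} Consider polynomials $\Phi$ in three variables $(\vartheta,\delta,\mu)$, whose coefficients are smooth complex functions on $\overline\Omega$. Give the variables the weights $1,1,2$, and write $\Phi_d$ for the part of weight $d$. We shall substitute
\begin{equation}\label{eq:subs}
\vartheta=\theta-\text{constant},\qquad \mu=\frac1\lambda,\qquad \delta^2=C_1\frac{\log\lambda}{\lambda},\qquad\text{where } C_1\min(mh)=6.
\end{equation}
After this substitution, the gradient and the Laplacian of $\Phi$ are given by
\[
\cD\Phi=\nabla\Phi+\partial_\vartheta\Phi\,\nabla\theta,\qquad
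\mathcal L\Phi=\Delta\Phi+2\nabla\theta\cdot\nabla\partial_\vartheta\Phi+\Delta\theta\,\partial_\vartheta\Phi+|\nabla\theta|^2\partial_\vartheta^2\Phi .
\]
Hence $\Delta e^{\lambda\Phi}=\lambda^2(\cD\Phi\cdot\cD\Phi+\mu\mathcal L\Phi)e^{\lambda\Phi}$. Introduce the operator
\[
q(F)=\frac{\zeta\cdot\nabla F}{h|\nabla\theta|^2}.
\]
We have $\RE q(h)=2mh$. Also $\RE q(y)=0$, because $\nabla\rho\cdot\nabla y=0$.

\begin{lemma}\label{lem:phase}
Let $G=\rho+G_1+G_2+G_3$ be a polynomial in $(\delta,\mu)$, and let $J\ge3$. There is a polynomial $\Phi$ with $\Phi|_{\vartheta=0}=G$ such that all terms of $\cD\Phi\cdot\cD\Phi+\mu\mathcal L\Phi$ have weight at least $J$. Its first terms do not depend on $J$, and
\[
\Phi_0=\rho,\qquad \Phi_1=G_1+ih\vartheta,\qquad \Phi_2=G_2+i\vartheta q(G_1)-\tfrac12q(h)\vartheta^2 .
\]
Moreover, $\Phi_3-G_3-i\vartheta q(G_2)$ does not depend on $G_2$ or $G_3$.
\end{lemma}

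\begin{proof}
With the stated $\Phi_0$ and $\Phi_1$, the equation of weight $0$ is $\zeta\cdot\zeta=0$. For $d\ge1$, the equation of weight $d$ reads
\[
2ih|\nabla\theta|^2\,\partial_\vartheta\Phi_{d+1}+2\zeta\cdot\nabla\Phi_d=\mathcal R_d,
\]
where $\mathcal R_d$ involves only $\Phi_0,\dots,\Phi_{d-1}$ and $\partial_\vartheta\Phi_d$, and $\mathcal R_1=0$. Integration in $\vartheta$ determines $\Phi_{d+1}$ from its value at $\vartheta=0$. The cases $d=1,2$ give the formulas.
\end{proof}

Let $B$ and $B'$ be real linear combinations of $\delta^2$ and $\mu$ with smooth coefficients, to be chosen below. For $\sigma=\pm1$, let $\Phi^\sigma$ be given by Lemma~\ref{lem:phase} with the data
\[
G=\rho+i\sigma k\delta y+iB+\sigma\delta B'.
\]
The interaction of two adjacent waves is described by
\[
\sM=\tfrac12\big(\Phi^\sigma(\vartheta+\tfrac\delta2)+\Phi^{-\sigma}(\vartheta-\tfrac\delta2)\big),\qquad
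\sN=\tfrac12\big(\Phi^\sigma(\vartheta+\tfrac\delta2)-\Phi^{-\sigma}(\vartheta-\tfrac\delta2)\big).
\]
Put $P=h/2+\sigma ky$, so that $\RE q(P)=mh$. Let $O_d$ denote terms of weight at least $d$. Lemma~\ref{lem:phase} gives
\begin{align}
\sM&=\rho+ih\vartheta-\tfrac12q(h)\vartheta^2+\sM_*+O_3,
&\sM_*&=iB-\delta^2\big(\tfrac18q(h)+\tfrac12\sigma k\,q(y)\big),\label{eq:M}\\
\sN&=\delta\big(iP-q(P)\vartheta\big)+\sN_3+O_4 .\label{eq:N}
\end{align}
Thus $\cD\sM=\zeta+O_1$ and $\cD\sN=\delta\nu+O_2$, where $\nu=i\nabla P-q(P)\nabla\theta$.

The definition of $q$ gives $\zeta\cdot\nu=0$. The component of $\nu$ in the complexification of $\Pi$ is therefore a multiple of the null vector $\zeta$. Taking the product with $\nabla\rho$ identifies this multiple, and we find
\begin{equation}\label{eq:nu}
\nu=i(m\zeta+\sigma n_\sigma).
\end{equation}

\step{Phase correction.} The polynomial $\sN_3|_{\vartheta=0}$ is a combination of $\delta^3$ and $\delta\mu$. Hence
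\[
\vartheta_*=\frac{\RE\sN_3|_{\vartheta=0}}{\delta\,mh}
\]
is a combination of $\delta^2$ and $\mu$. To the accuracy we need, the two waves have equal moduli at $\vartheta=\vartheta_*$. By Lemma~\ref{lem:phase}, the contribution of $B$ and $B'$ to $\sN_3$ is $\sigma\delta B'-\frac\delta2q(B)$. Consequently,
\[
h\vartheta_*+\IM\sM_*=B-\frac{\nabla\rho\cdot\nabla B}{2mh|\nabla\theta|^2}+\frac{\sigma B'}{m}+T_\sigma,
\]
where $T_\sigma$ is a real combination of $\delta^2$ and $\mu$ that does not depend on $B$ or $B'$. Choose $B'=-\frac m2(T_{1}-T_{-1})$. Then choose $B$ to solve
\[
B-\frac{\nabla\rho\cdot\nabla B}{2mh|\nabla\theta|^2}=\frac\pi2\mu-\frac12(T_1+T_{-1}).
\]
For each of the two coefficients of $B$, this is a linear ordinary differential equation along the fibres. We obtain, for both signs $\sigma$,
\begin{equation}\label{eq:lock}
h\vartheta_*+\IM\sM_*=\frac\pi2\mu .
\end{equation}

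\step{The auxiliary wave and the sum.} Let $c_\sigma=i\pi\sigma m$, which has a smooth logarithm. Let $\Psi^\sigma$ be given by Lemma~\ref{lem:phase} with the data $\rho+\sM_*+\mu\log c_\sigma$. Then
\begin{equation}\label{eq:Psi}
\Psi^\sigma=\sM+\mu\log c_\sigma+O_3 .
\end{equation}
Take an even cutoff $\chi\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. With $\sigma_j=(-1)^j$ and the substitution \eqref{eq:subs}, define
\[
E_j=\Big[\chi(\lambda^{2/5}\vartheta)\,e^{\lambda\Phi^{\sigma_j}}\Big]_{\vartheta=\theta-j\delta},\qquad
E_j'=\delta\Big[\chi(\lambda^{2/5}\vartheta)\,e^{\lambda\Psi^{\sigma_j}}\Big]_{\vartheta=\theta-(j+\frac12)\delta},
\]
and
\[
w^{\rm app}=\RE\sum_{j\in\mathbb Z}(E_j+E_j').
\]
At most $O(\lambda)$ terms are nonzero on $\Omega$. For $|\vartheta|\le2\lambda^{-2/5}$ we have $\lambda O_3=o(1)$, and therefore
\begin{equation}\label{eq:moduli}
|e^{\lambda\Phi^\sigma}|=e^{\lambda\rho-\lambda mh\vartheta^2+o(1)},\qquad
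\frac{|e^{\lambda\Psi^\sigma}|}{\pi m}=e^{\lambda\RE\sM+o(1)}=e^{\lambda\rho-\lambda mh(\vartheta^2+\delta^2/4)+o(1)}.
\end{equation}
The gradients of $E_j$ and $E_j'/\delta$ obey the same upper bounds, with an additional factor $C\lambda$. On the support of the derivative of the cutoff, these moduli are at most $Ce^{\lambda\rho-c\lambda^{1/5}}$. Lemma~\ref{lem:phase} now gives
\[
|\Delta w^{\rm app}|\le C_J\lambda^{3-2J/5}e^{\lambda\rho}.
\]

\subsection{Exact correction and proof of the theorem}

By Proposition~\ref{prop:carleman}, there is a real solution of $\Delta r_\lambda=\Delta w^{\rm app}$ in $\Omega$ with
\[
\|e^{-\lambda\rho}r_\lambda\|_{L^2(\Omega)}\le C_J\lambda^{3-2J/5}.
\]
The function $w_\lambda=w^{\rm app}-r_\lambda$ is harmonic. Since $\rho<0$ on $\{\tau<0\}$, it tends to zero locally uniformly there, with all derivatives. Interior estimates on balls of radius $1/\lambda$ give
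\begin{equation}\label{eq:r}
|\nabla r_\lambda|\le C_J\lambda^{4+n/2-2J/5}e^{\lambda\rho}\quad\text{on }A.
\end{equation}

\step{The normalized gradient.} At a point of $A$, choose $j$ with $j\delta\le\theta\le(j+1)\delta$. Put $\sigma=\sigma_j$ and $\vartheta=\theta-(j+\frac12)\delta$, so that $|\vartheta|\le\delta/2$. There $E_j+E_{j+1}=2e^{\lambda\sM}\cosh(\lambda\sN)$. Set
\[
a=\lambda\delta e^{\lambda\RE\sM},\qquad \omega=\lambda\IM\sM,\qquad
X=\frac{2\cosh(\lambda\sN)}{\delta},\qquad V=\frac{\nabla w_\lambda}{a}.
\]
By \eqref{eq:moduli},
\begin{equation}\label{eq:a}
a\ge c\lambda\delta\,e^{\lambda\rho-\lambda mh\delta^2/2}\ge\lambda^{-C_2}e^{\lambda\rho}
\end{equation}
for large $\lambda$, with $C_2$ independent of $J$. We fix $J$ so large that \eqref{eq:r} gives $\nabla r_\lambda=o(a)$.

For $l\ne j,j+1$, we have $|\theta-l\delta|\ge\delta$. By \eqref{eq:moduli}, \eqref{eq:a} and the choice of $C_1$, each such $\nabla E_l$ is $O(\lambda^{-3}a/\delta)$. Their sum is thus $o(a)$. Summing the Gaussian bounds \eqref{eq:moduli}, we see that the terms $E_l'$ with $l\ne j$ contribute to $V$ a vector $e$ such that
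\[
|e|\le C\exp\big(-\lambda mh\,\delta(\delta-2|\vartheta|)\big).
\]
Thus $e=O(1)$ everywhere, and $e=o(1)$ when $\vartheta=o(\delta)$. Using \eqref{eq:Psi} for $E_j'$, we obtain
\begin{equation}\label{eq:V}
V=\RE\Big\{e^{i\omega}\Big[(\zeta+O(\delta))X+2\sinh(\lambda\sN)\,(\nu+O(\delta))+c_\sigma\zeta\Big]\Big\}+e+o(1).
\end{equation}

\step{Absence of critical points.} Suppose that the lower bound in the theorem fails. Then there are $\lambda\to\infty$ and points $z_\lambda\in A$ with $\nabla(u+w_\lambda)(z_\lambda)\to0$. After extraction, $z_\lambda\to z$, the sign $\sigma$ is constant, and $e^{i\omega}$ converges. We cannot have $\tau(z)<0$, since there $\nabla w_\lambda\to0$ and $du\ne0$.

We claim that, along a further subsequence, $|V|$ is bounded away from zero, and that if $\tau(z)=0$, then $V/|V|$ converges to a vector different from $-\nabla u(z)/|\nabla u(z)|$. This gives a contradiction. Indeed, $aV\to-\nabla u(z)$. If $\tau(z)>0$, then $a\to\infty$ by \eqref{eq:a}, which contradicts the first part of the claim. If $\tau(z)=0$, the second part is contradicted. To prove the claim, note that
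\begin{equation}\label{eq:Y}
(\nabla u)^\perp=Y\ne0\qquad\text{on }\{\tau=0\},
\end{equation}
and distinguish two cases.

\medskip
\emph{Case 1: $|X|\to\infty$.} Since $|\sinh(\lambda\sN)|\le1+\delta|X|$, formula \eqref{eq:V} gives
\[
\frac V{|X|}=\RE\Big(e^{i\omega}\frac X{|X|}\,\zeta\Big)+o(1).
\]
Hence $|V|\to\infty$, and every limit of $V/|V|$ lies in $\Pi$. The claim follows from \eqref{eq:Y}.

\medskip
\emph{Case 2: $X$ converges.} Then $\lambda\sN=i\pi(l+\frac12)+\xi$, with $l\in\mathbb Z$ and $\xi=O(\delta)$. We may assume that the sign $\pm=(-1)^l$ is constant. We have
\[
\sinh(\lambda\sN)\to\pm i,\qquad X=\pm2i\xi/\delta+o(1).
\]
Since $\RE\sN=O(\delta/\lambda)$, formula \eqref{eq:N} forces $\vartheta=O(\delta^2)$. Hence $e=o(1)$ and
\[
\RE\sN=-\delta\,mh(\vartheta-\vartheta_*)+O(\delta^4).
\]
Because $\lambda\delta^3\to0$, it follows that $\IM X=\mp2m\,\lambda h(\vartheta-\vartheta_*)+o(1)$. By \eqref{eq:M} and \eqref{eq:lock},
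\[
\omega=\frac\pi2+\lambda h(\vartheta-\vartheta_*)+o(1)=\frac\pi2\mp\frac{\IM X}{2m}+o(1).
\]

From now on all coefficients are evaluated at $z$. Let $Z=\lim X+c_\sigma\mp2m$. Then $\lim\IM X=\IM Z-\pi\sigma m$, so
\[
\omega\to\omega_\infty=\frac\pi2\pm\Big(\frac{\sigma\pi}2-\frac{\IM Z}{2m}\Big),\qquad
\mp\cos\omega_\infty=\sigma\cos\frac{\IM Z}{2m}.
\]
By \eqref{eq:nu}, we have $2\sinh(\lambda\sN)\nu\to\mp2(m\zeta+\sigma n_\sigma)$. Substitution in \eqref{eq:V} yields
\begin{equation}\label{eq:limit}
V\to V_\infty=\RE\big(e^{i\omega_\infty}Z\zeta\big)+2\cos\Big(\frac{\IM Z}{2m}\Big)\,n_\sigma .
\end{equation}
The first term lies in $\Pi$ and has length $|Z||\nabla\rho|$. The second is orthogonal to $\Pi$, and equals $2n_\sigma\ne0$ when $Z=0$. Thus $V_\infty\ne0$.

Suppose that $\tau(z)=0$ and $V_\infty=-b\nabla u(z)$ with $b>0$. By \eqref{eq:Y}, the components orthogonal to $\Pi$ satisfy
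\[
2\cos\Big(\frac{\IM Z}{2m}\Big)\,n_\sigma=-bY.
\]
By \eqref{eq:n}, the cosine is negative and $b\le4k$. In particular $|Z|>\pi m$. Comparing the components in $\Pi$, we get
\[
\pi m|\nabla\rho|<|Z||\nabla\rho|\le4k|\nabla u|,
\]
which contradicts \eqref{eq:spike}. This proves the claim, and Theorem~\ref{thm:wave}.\qed

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Proposition~\ref{prop:collar}]
Take $v,\varphi,\theta$ and $f$ from Theorem~\ref{thm:steer}, and put $\tau=t-\varphi(x)$ on the collar. We first ensure that the gradient lines of $\tau$ that we need start in $\{\varphi<2\}$.

Choose an auxiliary metric that agrees with the given one on $\{t\le5/4\}$ and makes $\partial_t$ orthogonal to the level sets of $\tau$ on $\{t\ge3/2\}$. Such a metric is obtained with a cutoff in $t$. The level sets of $\tau$ are compact. The flow of $\nabla\tau/|\nabla\tau|^2$, for the auxiliary metric, therefore identifies $\{\tau>-\tau_0\}$ with $S\times(-\tau_0,\infty)$ for small $\tau_0>0$. Along this flow, $t$ increases in the region $\{t\ge3/2\}$. Hence, for small $\tau_1>0$, every flow line through the compact set
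\[
A=\{\tau\ge-\tau_1,\ t\le9/8\}
\]
meets $\{\tau=0\}$ at a point of $U=\{\varphi<2\}$.

Apply Theorem~\ref{thm:wave} on $U\times(-\tau_0,\infty)$, with $y=f$ and with $v$ in place of $u$. Its hypotheses hold because $A\cap\{\tau\le0\}\subset D_\varphi^2$. Near $A$ the two metrics agree, so $w_\lambda$ is harmonic there for the given metric.

Let $\chi(\tau)$ be a cutoff supported in $\{\tau>-\tau_1\}$ and equal to $1$ on $\{\tau\ge-\tau_1/2\}$. The function $v+\chi w_\lambda$ is defined on $\{t\le9/8\}$ and equals $v$ on $K_0$. Its gradient is bounded below there, uniformly for large $\lambda$. Indeed, on $\{\tau\ge-\tau_1/2\}$ this follows from Theorem~\ref{thm:wave}. The rest of the domain lies in $D_\varphi^2$, and there $\chi w_\lambda\to0$ in $C^1$.

Finally, $\Delta(v+\chi w_\lambda)\to0$ in $C^\infty$. Let $e_\lambda$ solve the Dirichlet problem on $\{t\le9/8\}$ with this right-hand side and zero boundary values. Then $e_\lambda\to0$ in $C^1$. For large $\lambda$, the function $v+\chi w_\lambda-e_\lambda$ is harmonic and noncritical on $\{t<9/8\}$, and is close to $u$ in $C^1(K_0)$.
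\end{proof}

This completes the proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:exist}.

\begin{proof}[Proof of Corollary~\ref{cor:cond}]
Extend $\mathsf a$ to a smooth positive definite field on $\R^n$. The metric $g=(\det\mathsf a)^{1/(n-2)}\mathsf a^{-1}$ satisfies $\sqrt{\det g}\,g^{-1}=\mathsf a$, so its harmonic functions are the solutions of $\operatorname{div}(\mathsf a\nabla u)=0$. Take for $f$ the trace of the function given by Corollary~\ref{cor:exist}.
\end{proof}

\appendix
\section{Technical results}\label{app}

We collect here the classical facts used above.

\begin{proposition}[Unique continuation and solvability~\cite{Aronszajn,Malgrange}]\label{prop:malgrange}
On a connected smooth Riemannian manifold, a harmonic function that vanishes on a nonempty open set vanishes identically. If the manifold $M$ is noncompact, then $\Delta:C^\infty(M)\to C^\infty(M)$ is surjective.
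\end{proposition}

\begin{proposition}[Weighted solvability]\label{prop:carleman}
Let $\Omega$ be a relatively compact open subset of a Riemannian manifold. Let $\rho$ be smooth near $\overline\Omega$, with $\nabla\rho\ne0$ and
\[
\nabla^2\rho(\nabla\rho,\nabla\rho)+\nabla^2\rho(\xi,\xi)>0
\qquad\text{whenever }\xi\cdot\nabla\rho=0,\ \ |\xi|=|\nabla\rho|,
\]
on $\overline\Omega$. For large $\lambda$ and every $F\in L^2(\Omega)$, there is a solution of $\Delta r=F$ with $\|e^{-\lambda\rho}r\|_{L^2}\le\|e^{-\lambda\rho}F\|_{L^2}$.
\end{proposition}

\begin{proof}
The hypothesis is H\"ormander's subellipticity condition. It gives the Carleman estimate
\[
\lambda^{3/2}\|e^{\lambda\rho}\phi\|_{L^2}\le C\|e^{\lambda\rho}\Delta\phi\|_{L^2},\qquad \phi\in C_c^\infty(\Omega);
\]
see~\cite[Chapter VIII]{H63} or~\cite{LL}. Apply the Hahn--Banach theorem to the functional $\Delta\phi\mapsto\int F\phi$.
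\end{proof}

\begin{proposition}[Positive harmonic functions in a cylinder]\label{prop:cyl}
Let $\mathcal O\subset\R^{n-1}$ be a bounded connected smooth domain. Let $W$ be positive and harmonic in the Euclidean cylinder $\mathcal O\times\R$, zero on its wall, and bounded on $\mathcal O\times[0,\infty)$. Then $dW\ne0$ on $\overline{\mathcal O}\times\R$.
\end{proposition}

\begin{proof}
Let $\psi_j$ be the Dirichlet eigenfunctions of $\mathcal O$, with eigenvalues $k_j^2$ and with $\psi_1>0$. The coefficients $a_j(s)=\int W(\cdot,s)\psi_j$ solve $a_j''=k_j^2a_j$. They are bounded for $s\ge0$, so $a_j=b_je^{-k_js}$. Hopf's lemma gives $|\psi_j|\le C_j\psi_1$, and hence $|a_j|\le C_ja_1$. Letting $s\to-\infty$ shows that $b_j=0$ for $j\ge2$. Thus $W$ is a positive multiple of $e^{-k_1s}\psi_1$, whose gradient vanishes nowhere on the closed cylinder.
\end{proof}

Let $S$ be a closed manifold of dimension at least two. We call $(f,\theta)\in C^\infty(S,\R^2)$ a \emph{generic pair} if two conditions hold. First, its $1$-jet is transverse to the rank strata, so that $\Gamma=\{df\wedge d\theta=0\}$ is a compact curve. Second, $f|_\Gamma$ is a Morse function.

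\begin{proposition}\label{prop:generic}
Generic pairs form an open dense subset of $C^\infty(S,\R^2)$. The curve $\Gamma$ and the critical points of $f|_\Gamma$ vary continuously under small perturbations of a generic pair, and the number of these points does not change.
\end{proposition}

\begin{proof}
Openness and continuity follow from transversality. Maps into the plane with only folds and cusps are dense; see~\cite{Levine}. For such a map, the restriction to $\Gamma$ is an immersion except at finitely many points, where its second derivative is nonzero. By Sard's theorem, $(f+\epsilon\theta)|_\Gamma$ is a Morse function for almost every $\epsilon$. Replacing $f$ by $f+\epsilon\theta$ does not change $\Gamma$.
\end{proof}

\end{document}
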